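\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{dfn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cU}{\mathcal U}
\newcommand{\dd}{\mathtt d}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Heis}{Heis}
\DeclareMathOperator{\spn}{span}

\begin{document}
\title{Highest Weight Theory for Semibounded Representations}
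\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A smooth unitary representation $\pi$ of a Lie group is semibounded if the operators $-i\dd\pi(x)$ have a common lower bound on a non-empty open subset of the Lie algebra. We develop a highest weight theory for these representations. It applies to every connected locally convex Lie group with an exponential function and needs neither a spectral gap nor a complexification. We first show that a semibounded factor representation is determined, together with its commutant, by the compression of the Lie algebra to an arbitrarily small window at the bottom of the spectrum. We then prove that each extreme point of a ground state face of the momentum set is the highest weight of a unique irreducible representation, which is weakly contained in $\pi$. Two such highest weight representations are weakly equivalent if and only if their momentum sets agree. As an application, vacuum representations are determined by coadjoint orbits, and for separable groups they satisfy a Stone--von Neumann theorem exactly when the classical frequencies are bounded away from zero.
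\end{abstract}

\tableofcontents

\section{Introduction}

The irreducible semibounded representations of a connected finite-dimensional Lie group are its unitary highest weight representations. Each is determined by one coadjoint orbit, which consists of the extreme points of its momentum set (\cite{Ne00}). In infinite dimensions, semibounded representations have been classified for several families of groups (\cite{Ne17}), but no theorem of the highest weight is known for a general Lie group. In this paper we prove one.

Let $G$ be a connected Lie group, modeled on a locally convex space, with Lie algebra $\g$ and a smooth exponential function. Let $\pi$ be a unitary representation on $\cH$ whose space $\cH^\infty$ of smooth vectors is dense. We write $\pi(\exp ty)=e^{itH_y}$ and
$$e_\pi(y):=\inf\Spec H_y,\qquad y\in\g.$$
Let $W_\pi$ be the open cone of all points near which $e_\pi$ is bounded from below. Then $\pi$ is \textit{semibounded} if $W_\pi\neq\emptyset$. The \textit{momentum} of a smooth unit vector $v$ is the functional $\Phi(v)(y)=\la H_yv,v\ra$. The \textit{momentum set} $I_\pi\subset\g'$ is the weak-$*$-closed convex hull of all momenta, so that $e_\pi(y)=\inf\la I_\pi,y\ra$.

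The standard tool for classification is holomorphic induction. It was developed for Banach--Lie groups in \cite{Ne13}, for Fr\'echet--Lie groups of Baker--Campbell--Hausdorff type in \cite{Ne14,Ni23}, and for the Virasoro group in \cite{NS15}. It recovers $\pi$ from the ground states of a Hamiltonian $H_x$. For this it needs a triangular decomposition of $\g_\C$, which usually comes from a gap in the spectrum of $\ad x$, and it needs ground states to exist. Both requirements can fail for the oscillator groups $G_A$ of Zellner \cite{Ze15} when $\inf\Spec A=0$. The complex semigroups of \cite{Ne08,Ze15} and the smoothing operators of \cite{NSZ15} do not need a gap. They produce $C^*$-algebras and direct integral decompositions, but they do not say which data determine a representation.

Our first result supplies such data. Fix $x\in W_\pi$ and $E>e_\pi(x)$, and let $P$ be the spectral projection of $H_x$ for the energies below $E$. \textit{A semibounded factor representation is determined up to unitary equivalence by the bounded operators $PH_yP$, $y\in\g$, and its commutant is isomorphic to theirs} (Theorem~\ref{low}). Here $E$ may be arbitrarily close to $e_\pi(x)$, and $H_x$ need not have eigenvectors.

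The second result is the theorem of the highest weight. For $x\in W_\pi$ consider the compact face
$$F_\pi(x):=\{\alpha\in I_\pi:\alpha(x)=e_\pi(x)\}.$$
We call $\pi$ a highest weight representation if it has a cyclic vector whose momentum $\lambda$ is an extreme point of such a face. \textit{These representations are irreducible and determined by $(x,\lambda)$. For every semibounded $\pi$, each extreme point of $F_\pi(x)$ is the highest weight of a representation weakly contained in $\pi$. Two highest weight representations are weakly equivalent if and only if they have the same momentum set} (Theorem~\ref{hw}).

If $F_\pi(x)$ is a single point $\lambda$, we call the highest weight representation a vacuum representation. \textit{It depends only on the coadjoint orbit of $\lambda$, and the spectral gap of $H_x$ is the lowest frequency of the classical flow at $\lambda$. For separable $G$ it is the only irreducible representation in its weak equivalence class if and only if this number is positive} (Theorem~\ref{vac}). Thus the role of the condition $\inf\Spec A>0$ for oscillator groups (\cite{Ze14,Ze15}) is an instance of a general fact.

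The comparison of positive and negative frequencies in our proofs goes back to the uniqueness theorems for the vacuum of a linear Bose field by Segal \cite{Se62}, Weinless \cite{We69} and Kay \cite{Ka79}. Tanimoto \cite{Ta11} proved such a theorem for loop algebras on the line. The question whether ground states determine a representation is studied for topological groups in \cite{NR21}. Extreme points of momentum sets are studied for unitary groups of $C^*$-algebras in \cite{BN12}.

The paper is organized as follows. Section~2 contains energy estimates and a compactness lemma. In Section~3 we prove the first result by an argument based on Liouville's Theorem. In Section~4 we show that the compressions to the ground states span a weakly dense subspace of a Lie algebra of bounded operators. Extremality of $\lambda$ produces approximate lowering operators in this algebra, which replace the missing root vectors. The required estimate is proved in the appendix. Section~5 treats $C^*$-algebras, vacuum representations and oscillator groups.

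The theory has two limits. It does not describe intrinsically which pairs $(x,\lambda)$ occur; this is the unitarity problem, which depends on the group. Moreover, the momentum set does not determine the weak equivalence class of an arbitrary irreducible semibounded representation. Proposition~\ref{counter} gives a counterexample for a Banach--Lie group, so in general one needs the finer invariant of Theorem~\ref{low}.

\section{Semibounded representations}

Throughout, $G$ is as in the introduction, and representations are unitary and continuous. Inner products are linear in the first argument. Let $\cU$ be the enveloping algebra of $\g_\C$ with its filtration $(\cU_n)$. For $y\in\g$ put $\hat y:=-iy\in\cU$. Then $\cU$ is a $*$-algebra with $\hat y^*=\hat y$ and $\widehat{[y,z]}=i[\hat y,\hat z]$. It acts on smooth vectors, with $\hat y$ acting as $H_y$. Once $x\in W_\pi$ is fixed, we write
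$$H:=H_x,\qquad y_t:=\Ad(\exp tx)y,\qquad\text{so that}\quad \hat y_t=e^{itH}\hat ye^{-itH}.$$
We use two known facts.
\begin{itemize}
\item If $x\in W_\pi$, then $\cH^\infty=\bigcap_k\cD(H^k)$ (\cite[Thm.~3.4]{NSZ15}).
\item A vector $v$ is smooth if $g\mapsto\la\pi(g)v,v\ra$ is smooth (\cite[Thm.~7.2]{Ne10}).
\end{itemize}

\subsection{Energy estimates}

The following estimates are of Nelson's commutator type, cf.\ \cite{NSZ15}.

\begin{lem}\label{est}
Let $x\in W_\pi$. There are $c\in\R$ and continuous seminorms $p_k$ on $\g$ such that $N:=H+c\geq1$ and
$$\|N^{k-1/2}\hat yv\|\leq p_k(y)\|N^{k+1/2}v\|\qquad\text{for } k\geq0,\ y\in\g,\ v\in\cH^\infty.$$
In particular
\begin{equation}\label{prod}
\|\hat y_1\cdots\hat y_nv\|\leq p_1(y_1)\cdots p_n(y_n)\|N^{n+1/2}v\|.
\end{equation}
\end{lem}
\begin{proof}
Choose $c$ and an absolutely convex $0$-neighborhood $V$ with $e_\pi\geq1-c$ on $x+V$. Let $p_0$ be the gauge of $V$. Since $N\pm\hat y\geq0$ for $y\in V$, we have $|\la\hat yv,v\ra|\leq p_0(y)\la Nv,v\ra$ for all $y$. Hence the symmetric operator $N^{-1/2}\hat yN^{-1/2}$ has norm at most $p_0(y)$. This is the case $k=0$. The general case follows from
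$$N^k\hat y=\sum_{j=0}^k\binom kj(-i)^j\,\widehat{(\ad x)^jy}\;N^{k-j},$$
with $p_k(y):=\sum_j\binom kjp_0((\ad x)^jy)$.
\end{proof}

\begin{lem}\label{integ}
Let $x\in W_\pi$, and let $\mathcal F\subset\cH^\infty$ be a subspace which is invariant under $e^{i\R H}$ and for which $\pi(G)\mathcal F$ is total. Put $\cD:=\spn\cU\mathcal F$.
\begin{itemize}
\item[\rm(a)] $\cD$ is dense in $\cH^\infty$ for each of the norms $\|N^k\cdot\|$.
\item[\rm(b)] Let $\rho$ be a smooth representation and $T:\cH\to\cH_\rho$ a bounded operator which maps $\cD$ to smooth vectors and commutes with $\cU$ on $\cD$. Then $T$ intertwines $\pi$ and $\rho$.
\end{itemize}
\end{lem}
\begin{proof}
We first observe that a bounded operator $T$ is intertwining if
\begin{equation}\label{weak}
\la T\hat yv,w\ra=\la Tv,\hat yw\ra\qquad\text{for all $y\in\g$ and all smooth $v,w$.}
\end{equation}
Indeed, the smooth function $g\mapsto\la T\pi(g)v,\rho(g)w\ra$ then has differential zero, and $G$ is connected.

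(a) Let $R$ be the projection onto $\overline\cD$. As $\cD$ is invariant under $e^{i\R H}$, the operator $R$ commutes with $H$ and thus preserves $\cH^\infty$. The closure of $\cD$ in the norm $\|N^k\cdot\|$ contains $f(H)\cD$, hence $f(H)\overline\cD$, for every Schwartz function $f$. It therefore contains $R\cH^\infty$. By Lemma~\ref{est}, $R\cH^\infty$ is invariant under $\cU$. Since the $\hat y$ are symmetric, $R$ satisfies \eqref{weak}. Hence $R$ commutes with $\pi(G)$, and so $R=1$.

(b) Equation \eqref{weak} holds for $v\in\cD$. It extends to $v\in\cH^\infty$ by (a) and Lemma~\ref{est}.
\end{proof}

\subsection{Limits of vectors of bounded energy}

The \textit{state} of a unit vector $v$ is the function $\vp_v(g)=\la\pi(g)v,v\ra$. Let $\pi^{(\infty)}$ be the sum of countably many copies of $\pi$; it has the same momentum set as $\pi$. We say that $\sigma$ is \textit{weakly contained} in $\pi$, and write $\sigma\prec\pi$, if every state of $\sigma$ is a limit of states of $\pi^{(\infty)}$, uniformly on compact sets. \textit{Weak equivalence} means mutual weak containment. If $\sigma\prec\pi$, then
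\begin{equation}\label{meas}
\|\sigma(\mu)\|\leq\|\pi(\mu)\|
\end{equation}
for all compactly supported Radon measures $\mu$ on $G$ and for their norm limits. In particular the spectrum of each $H_y$ in $\sigma$ is contained in its spectrum in $\pi$. For smooth $\sigma$ this gives $e_\sigma\geq e_\pi$, that is, $I_\sigma\subset I_\pi$.

\begin{lem}\label{limit}
Let $x\in W_\pi$ and $E\in\R$. Let $(v_i)$ be a net of unit vectors for $\pi^{(\infty)}$ in the spectral subspace $H\leq E$. Then there is a smooth representation $\sigma\prec\pi$ with a smooth cyclic unit vector $v$ such that, along a subnet, $\vp_{v_i}\to\vp_v$ uniformly on compact sets and $\la av_i,v_i\ra\to\la av,v\ra$ for all $a\in\cU$.
\end{lem}
\begin{proof}
We may replace $\pi$ by $\pi^{(\infty)}$. On $G\times\g^n$ consider
$$\vp_i^n(g,y_1,\dots,y_n):=\la\pi(g)\dd\pi(y_1)\cdots\dd\pi(y_n)v_i,v_i\ra.$$
By \eqref{prod}, $|\vp_i^n|\leq C_n\,p_1(y_1)\cdots p_n(y_n)$ for all $i$. For a smooth curve $\gamma$ with left logarithmic derivative $\delta\gamma$ we have
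\begin{equation}\label{ftc}
\vp_i^n(\gamma(t),\mathbf y)-\vp_i^n(\gamma(0),\mathbf y)=\int_0^t\vp_i^{n+1}(\gamma(s),\delta\gamma(s),\mathbf y)\,ds.
\end{equation}
If $\gamma:[0,1]\to G$ is the segment from $g_0$ to $g$ in a chart, then $\sup_sp_1(\delta\gamma(s))\to0$ as $g\to g_0$. Hence $(\vp_i^n)_i$ is equicontinuous for each $n$. Along a subnet, all these nets converge uniformly on compact sets to continuous functions $\vp^n$. These are multilinear in $\mathbf y$ and satisfy \eqref{ftc}.

Thus $\vp^n$ is $C^1$, and its differential is expressed by $\vp^n$, $\vp^{n+1}$ and the Maurer--Cartan form. By induction all $\vp^n$ are smooth. Let $(\sigma,v)$ be the GNS representation of the positive definite function $\vp^0$. Then $v$ is smooth, and \eqref{ftc} gives the convergence on $\cU$. The states of the vectors in $\spn\sigma(G)v$ are limits of states of $\pi$, so that $\sigma\prec\pi$.
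\end{proof}

The same segments, together with \eqref{prod}, show that $g\mapsto\pi(g)f(H)$ is norm continuous for $f\in C_c(\R)$, and hence for $f\in C_0(\R)$.

\section{The low energy part of a representation}

In this section we show that the Lie algebra, compressed to low energies, determines the representation.

\begin{dfn}
Fix $x\in\g$ and an interval $J=\,]-\infty,E[$ or $J=\,]-\infty,E]$ with $E\in\R$. For a representation $\pi$ with $x\in W_\pi$ put $P:=1_J(H)$ and $\cH_J:=P\cH\subset\cH^\infty$. By \eqref{prod}, $aP$ is bounded for every $a\in\cU$. The \textit{low energy part} of $\pi$ is the continuous linear map
$$\pi_J:\g\to B(\cH_J),\qquad\pi_J(y):=P\hat yP.$$
We call $\pi$ \textit{$J$-generated} if $\pi(G)\cH_J$ is total.
\end{dfn}

Since $P\in\pi(G)''$, a factor representation is $J$-generated as soon as $P\neq0$. This holds for every $E>e_\pi(x)$.

\begin{thm}\label{low}
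Let $\pi$ and $\rho$ be $J$-generated representations with $x\in W_\pi\cap W_\rho$. Restriction to $\cH_J$ is a bijection from the intertwining operators of $\pi$ and $\rho$ onto the bounded operators $T$ with $T\pi_J(y)=\rho_J(y)T$ for all $y\in\g$. Moreover:
\begin{itemize}
\item[\rm(a)] Restriction is a $*$-isomorphism $\pi(G)'\to\pi_J(\g)'$.
\item[\rm(b)] $\pi$ and $\rho$ are unitarily equivalent if and only if $\pi_J$ and $\rho_J$ are.
\end{itemize}
\end{thm}
\begin{proof}
All assertions follow from (a), applied to $\pi\oplus\rho$. Restriction is clearly an injective $*$-homomorphism $\pi(G)'\to\pi_J(\g)'$. We have to extend a given unitary $T\in\pi_J(\g)'$. We regard $T$ as an operator on $\cH$ which vanishes on the range of $Q:=1-P$.

\textbf{Step 1:} $T$ commutes with $PaP$ for all $a\in\cU$.

This holds on $\cU_1$. Assume that it holds on $\cU_n$, and let $a\in\cU_n$, $y\in\g$. As $[\hat y_t,a]\in\cU_n$, we have
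$$X(t):=[T,P\hat y_taP]=[T,Pa\hat y_tP].$$
Insert $1=P+Q$ between $\hat y_t$ and $a$. The terms with $P$ commute with $T$. With $K:=H-E$ we obtain
\begin{align}
X(t)&=\big[T,\ (e^{itK}P)\,(\hat yP)^*\,(e^{-itK}Q)\,(aP)\big],\label{lower}\\
X(t)&=\big[T,\ (a^*P)^*\,(e^{itK}Q)\,(\hat yP)\,(e^{-itK}P)\big].\label{upper}
\end{align}
All factors in parentheses are bounded. Moreover $K\leq0$ on the range of $P$, and $K\geq0$ on the range of $Q$. Hence \eqref{lower} extends to a bounded weakly continuous function on the closed lower half-plane which is holomorphic in the interior. In the same way \eqref{upper} extends to the upper half-plane. By the theorems of Morera and Liouville, $X$ is constant.

Now put $t=is$ in \eqref{upper} and let $s\to\infty$. The contractions $e^{-sK}Q$ and $e^{sK}P$ both converge strongly. The first tends to $0$ if $E\in J$, and the second tends to $0$ if $E\notin J$. Thus $X=0$, and $T$ commutes with $P\hat yaP$.

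\textbf{Step 2:} $T$ extends to an element of $\pi(G)'$.

For $a,b\in\cU$ and $v,w\in\cH_J$, Step~1 yields
$$\la aTv,bTw\ra=\la Pb^*aPTv,Tw\ra=\la av,bw\ra.$$
Therefore $av\mapsto aTv$ defines an isometry of $\cD=\spn\cU\cH_J$ onto itself which commutes with $\cU$. By Lemma~\ref{integ}, it extends to an element of $\pi(G)'$.
\end{proof}

\begin{cor}\label{bicomm}
For every $\pi$ with $x\in W_\pi$ we have $P\pi(G)P\subset\pi_J(\g)''$.
\end{cor}
\begin{proof}
Apply Theorem~\ref{low}(a) to the subrepresentation generated by $\cH_J$.
\end{proof}

\begin{rmk}
For $J=\,]-\infty,e_\pi(x)]$ the map $\pi_J$ vanishes on $[x,\g]$. Suppose that $[x,\g]$ and the centralizer of $x$ span a dense subspace of $\g$. Then Theorem~\ref{low} says that a representation generated by its ground states is determined by the action of the centralizer on them. For semibounded representations this extends the uniqueness and commutant theorems of holomorphic induction (\cite{Ne13,Ni23}) to groups without an analytic structure.
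\end{rmk}

\section{Highest weights}

In this section we pass from operator-valued data to points of the momentum set. We fix $x\in W_\pi$ and put
$$J:=\,]-\infty,e_\pi(x)],\qquad r:=\pi_J,\qquad K:=H-e_\pi(x).$$
A \textit{ground vector} is a unit vector in $\cH_J=\ker K$. Equivalently, it is a smooth unit vector with momentum in $F_\pi(x)$.

\subsection{Ground vectors}

\begin{lem}\label{exist}
The set $F_\pi(x)$ is non-empty, convex and weak-$*$-compact. Each $\lambda\in F_\pi(x)$ is the momentum of a cyclic ground vector of a smooth representation $\sigma\prec\pi$.
\end{lem}
\begin{proof}
Every $\alpha\in I_\pi$ satisfies $|\alpha(y)|\leq p_0(y)(\alpha(x)+c)$. So the sets $\{\alpha\in I_\pi:\alpha(x)\leq E\}$ are compact, which gives the first assertion.

Write $\lambda=\lim\Phi(w_i)$ with smooth unit vectors $w_i$ for $\pi^{(\infty)}$, and put $u_i:=1_{[0,1]}(K)w_i$. Then
$$\|N^{1/2}(w_i-u_i)\|^2\leq C\la Kw_i,w_i\ra\to0.$$
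By Lemma~\ref{est}, the momenta of $u_i/\|u_i\|$ also tend to $\lambda$. Lemma~\ref{limit} provides $(\sigma,v)$ with $\Phi(v)=\lambda$. Since $e_\sigma(x)\geq e_\pi(x)=\lambda(x)$, the vector $v$ is a ground vector.
\end{proof}

Let $v$ be a ground vector with momentum $\lambda$. Let $\nu_y$ be the spectral measure of $K$ for the vector $\xi_y:=(\hat y-\lambda(y))v$. From $\xi_{y_t}=e^{itK}\xi_y$ we get
\begin{equation}\label{sine}
\lambda([y_t,y])=i\la[\hat y_t,\hat y]v,v\ra=2\int\sin(t\kappa)\,d\nu_y(\kappa).
\end{equation}
Thus the restriction of $\nu_y$ to $]0,\infty[$ depends only on $x$, $\lambda$ and $y$. In particular, two ground vectors $v,v'$ with the same momentum satisfy
\begin{equation}\label{diff}
\|\hat yv\|^2-\|\hat yv'\|^2=\|r(y)v\|^2-\|r(y)v'\|^2.
\end{equation}

\begin{lem}\label{lie}
The weak operator closure $\fl$ of $\R1+r(\g)$ satisfies $i[\fl,\fl]\subset\fl$.
\end{lem}
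\begin{proof}
We have
$$r([y_t,z])=i(\hat yP)^*e^{-itK}(\hat zP)-i(\hat zP)^*e^{itK}(\hat yP).$$
The means of these operators over $t\in[0,s]$ lie in $\fl$. As $s\to\infty$ they tend weakly to $i[r(y),r(z)]$, by the Mean Ergodic Theorem. The assertion follows because multiplication is separately weakly continuous.
\end{proof}

Consequently $e^{itX}\fl e^{-itX}=\fl$ for $X\in\fl$. We put $\fl_\C:=\fl+i\fl$.

\begin{lem}\label{ward}
Let $v,v'$ be ground vectors with the same momentum $\lambda$. Assume that for all $y\in\g$ and $\eta>0$ there is $Z\in\fl_\C$ with
$$Z+Z^*=r(y)-\lambda(y),\qquad\|Zv\|<\eta,\qquad\|Zv'\|<\eta.$$
Then $\vp_v=\vp_{v'}$.
\end{lem}
\begin{proof}
The weakly continuous functional $d(S):=\la Sv,v\ra-\la Sv',v'\ra$ vanishes on $\fl$. Suppose that it vanishes on all products of $n$ elements of $\fl$, and let $S$ be such a product. For $Y:=r(y)-\lambda(y)$ we have
$$SY=SZ+Z^*S+[S,Z^*].$$
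By Lemma~\ref{lie}, $[S,Z^*]$ is a linear combination of products of $n$ elements of $\fl$. Hence $|d(SY)|\leq4\eta\|S\|$ for every $\eta$. Thus $d(SY)=0$, and $d(S\fl)=0$ by continuity. By induction $d$ vanishes on $r(\g)''$, and Corollary~\ref{bicomm} applies.
\end{proof}

\begin{lem}\label{convex}
Let $\lambda$ be an extreme point of a compact convex set $F\subset\g'$. Let $y_1,\dots,y_k\in\g$ and $\eps>0$. There are $b\in\R$ and $z\in\g$ with $b+\lambda(z)<\eps$ and
$$b+\alpha(z)\geq\max_j|\alpha(y_j)-\lambda(y_j)|\qquad\text{for all }\alpha\in F.$$
\end{lem}
\begin{proof}
Let $C\subset F\times\R$ be the convex hull of the graphs of the $2k$ affine functions $\pm(\alpha(y_j)-\lambda(y_j))$. It is compact, and by extremality its only point over $\lambda$ is $(\lambda,0)$. Separate $(\lambda,\eps)$ strictly from $C$ by a closed hyperplane. Since $(\lambda,0)\in C$, this hyperplane is the graph of a function $b+\alpha(z)$, and $C$ lies below it.
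\end{proof}

\begin{prop}\label{unique}
Let $\lambda$ be an extreme point of $F_\pi(x)$, and let $v$ be a ground vector with momentum $\lambda$.
\begin{itemize}
\item[\rm(a)] Every ground vector with momentum $\lambda$ has the state $\vp_v$.
\item[\rm(b)] If $(w_i)$ is a net of ground vectors with $\Phi(w_i)\to\lambda$, then $\|\hat yw_i\|\to\|\hat yv\|$ for all $y\in\g$.
\end{itemize}
\end{prop}
\begin{proof}
(a) Given $y$ and $\eps$, apply Lemma~\ref{convex} to $F_\pi(x)$ with $y_1=y$. Put
$$X:=b+r(z),\qquad Y:=r(y)-\lambda(y).$$
All ground vectors have their momenta in $F_\pi(x)$, so $-X\leq Y\leq X$. Let $Z\in\fl_\C$ be the operator of Lemma~\ref{lowering} for $\delta=\eps^{1/3}$. Then $Z+Z^*=Y$, and
\begin{equation}\label{small}
\|Zw\|\leq C(1+\|Y\|)\,\eps^{1/3}\qquad\text{for ground vectors $w$ with }\la Xw,w\ra<\eps.
\end{equation}
Every ground vector with momentum $\lambda$ has this property. As $\eps$ is arbitrary, Lemma~\ref{ward} applies.

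(b) By Lemma~\ref{limit}, every subnet has a further subnet along which $\|\hat yw_i\|\to\|\hat yw\|$, where $w$ is a vector of momentum $\lambda$ in some $\sigma\prec\pi$. Since $I_{\pi\oplus\sigma}=I_\pi$, part (a) for $\pi\oplus\sigma$ gives $\vp_w=\vp_v$. Hence $\|\hat yw\|=\|\hat yv\|$.
\end{proof}

\subsection{The theorem of the highest weight}

\begin{dfn}
A representation $\pi$ with $x\in W_\pi$ is a \textit{highest weight representation for $x$} if it has a cyclic ground vector $v$ whose momentum $\lambda$ is an extreme point of $F_\pi(x)$. We call $\lambda$ a \textit{highest weight}.
\end{dfn}

\begin{thm}\label{hw}
\begin{itemize}
\item[\rm(a)] A highest weight representation is irreducible. Up to a phase, $v$ is its only smooth unit vector with momentum $\lambda$.
\item[\rm(b)] Any two highest weight representations for $x$ with the same highest weight $\lambda$ are equivalent. We denote them by $\pi_{x,\lambda}$.
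\item[\rm(c)] Let $\pi$ be any semibounded representation and $x\in W_\pi$. For every extreme point $\lambda$ of $F_\pi(x)$ the representation $\pi_{x,\lambda}$ exists and is weakly contained in $\pi$.
\item[\rm(d)] Two highest weight representations, possibly for different $x$, are weakly equivalent if and only if they have the same momentum set.
\end{itemize}
\end{thm}
\begin{proof}
(a) Suppose that $R\neq0,1$ is a projection in $\pi(G)'$. Then $Rv$ and $(1-R)v$ are non-zero, and $\lambda$ is a proper convex combination of the momenta of their normalizations. Both momenta are therefore $\lambda$. Proposition~\ref{unique}(a) gives $\la\pi(g)Rv,v\ra=\|Rv\|^2\vp_v(g)$. Thus $Rv=\|Rv\|^2v$, which is impossible. The second assertion also follows from Proposition~\ref{unique}(a), because in an irreducible representation a state determines its vector up to a phase.

(b) Let $(\pi,v)$ and $(\pi',v')$ be the two representations. We form $r$ and $\fl$ for $\pi\oplus\pi'$. The vectors $v,v'$ define the same functional on $\fl$, and $\fl$ preserves the ground space of each summand. We do not know that $\lambda$ is extreme in $F_{\pi\oplus\pi'}(x)$, so a further argument is needed.

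\textbf{Step 1:} $\|\hat yv\|=\|\hat yv'\|$ for all $y\in\g$.

Let $\eta>0$. By Proposition~\ref{unique}(b) there is a neighborhood
$$O=\{\alpha:\max_j|\alpha(y_j)-\lambda(y_j)|<\eps_0\},\qquad y_1=y,$$
such that $\big|\|\hat yw\|^2-\|\hat yv\|^2\big|<\eta$ for all ground vectors $w$ of $\pi$ with momentum in $O$, and likewise for $(\pi',v')$. For $\eps<\eps_0$ apply Lemma~\ref{convex} to $F_\pi(x)$ and $y_1,\dots,y_k$. Define $X$, $Y$, $\delta$ and $Z$ as in the proof of Proposition~\ref{unique}. On the ground space of $\pi$ we have $-X\leq Y\leq X$, so \eqref{small} holds there.

Put $v_t:=e^{-itX}v$ and $v'_t:=e^{-itX}v'$. These ground vectors again define the same functional on $\fl$. Their common momentum lies in $O$, since $\la Xv_t,v_t\ra<\eps$. Apply an invariant mean on $\R$ to the functions $t\mapsto\la Sv_t,v_t\ra$ and $t\mapsto\la Sv'_t,v'_t\ra$. This yields states $\omega,\omega'$ of $B(\cH_J)$ which agree on $\fl$ and are invariant under conjugation with $e^{itX}$. Equation \eqref{diff} for $v_t,v'_t$ gives
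\begin{equation}\label{compare}
\|\hat yv\|^2-\|\hat yv'\|^2\leq2\eta+\omega(Y^2)-\omega'(Y^2).
\end{equation}

Let $Y_t:=e^{itX}Ye^{-itX}$. By Bochner's Theorem, $\omega(YY_t)=\int e^{it\kappa}d\nu(\kappa)$ for a positive measure $\nu$, which is supported in $[-2\|X\|,2\|X\|]$. Define $\nu'$ in the same way from $\omega'$. Since $[Y,Y_t]\in\fl_\C$, the measures $\nu$ and $\nu'$ have the same odd part. Hence
$$\omega(Y^2)-\omega'(Y^2)=\nu(\R)-\nu'(\R)\leq2\,\nu(]-\infty,0]).$$
The function $\vartheta$ in the definition of $Z$ is at least $\frac12$ on $]-\infty,0]$. With \eqref{small} we obtain
$$\nu(]-\infty,0])\leq4\int\vartheta(\kappa/\delta)^2d\nu(\kappa)=4\,\omega(Z^*Z)\leq4C^2(1+\|Y\|)^2\eps^{2/3}.$$
Letting first $\eps$ and then $\eta$ tend to $0$ in \eqref{compare}, we get $\|\hat yv\|\leq\|\hat yv'\|$. Equality follows by symmetry.

\textbf{Step 2:} $\vp_v=\vp_{v'}$.

By Step~1 and \eqref{diff}, the functionals of $v$ and $v'$ agree on all squares $r(y)^2$. By Lemma~\ref{lie} they also agree on all commutators $[r(y),r(z)]$. Hence they agree on $r(\g)r(\g)$, and by continuity on $\fl\cdot\fl$. Thus $\|Zv'\|=\|Zv\|$ for all $Z\in\fl_\C$. By \eqref{small}, the hypothesis of Lemma~\ref{ward} is satisfied. As $v$ and $v'$ are cyclic, $\pi$ and $\pi'$ are equivalent.

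(c) The representation $\sigma$ of Lemma~\ref{exist} satisfies $\lambda\in F_\sigma(x)\subset F_\pi(x)$. So $\lambda$ is extreme in $F_\sigma(x)$.

(d) Weakly equivalent smooth representations have the same momentum set. Conversely, let $\pi=\pi_{x,\lambda}$ and $I_\rho=I_\pi$. Then $x\in W_\rho$ and $\lambda$ is extreme in $F_\rho(x)$. Hence $\pi\prec\rho$ by (b) and (c). Now exchange $\pi$ and $\rho$.
\end{proof}

\begin{rmk}
\begin{itemize}
\item[\rm(a)] Let $\pi_0$ be the sum of all the representations $\pi_{x,\lambda}$ in Theorem~\ref{hw}(c). It depends only on $I_\pi$, and it is weakly contained in every smooth representation with this momentum set. By the Krein--Milman Theorem, $e_{\pi_0}=e_\pi$ on $W_\pi$.
\item[\rm(b)] If $\pi$ is bounded, i.e., $W_\pi=\g$, we may take $x=0$. Then the theorem applies to all extreme points of $I_\pi$.
\end{itemize}
\end{rmk}

\section{Application to $C^*$-algebras and vacuum representations}

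\subsection{Generators for the host algebra}

For $x\in W_\pi$ let $\cA$ be the $C^*$-algebra generated by the operators $\pi(g)f(H)\pi(h)$ with $g,h\in G$ and $f\in C_0(\R)$. This is the host algebra of \cite{NSZ15}. The operators $\pi(g)$ are multipliers of $\cA$. Hence a non-degenerate representation $\beta$ of $\cA$ defines unitary operators $\sigma(g)$ by $\sigma(g)\beta(S)=\beta(\pi(g)S)$. The next lemma is essentially contained in \cite[Sect.~4]{NSZ15}; we prove the form that we need.

\begin{lem}\label{host}
The representation $\sigma$ is smooth and weakly contained in $\pi$. If $H^\sigma$ is its Hamiltonian for $x$, then $\beta(f(H))=f(H^\sigma)$ for $f\in C_0(\R)$, and $\sigma(G)'=\beta(\cA)'$. If $\beta$ is faithful, then $\sigma$ is weakly equivalent to $\pi$.
\end{lem}
\begin{proof}
Consider unit vectors $\xi$ with $\beta(f(H))\xi=\xi$ for some real $f\in C_c(\R)$. Their $G$-translates are total. The state of $\cA$ defined by such a $\xi$ is a weak-$*$-limit of states defined by unit vectors $w_i$ for $\pi^{(\infty)}$. The states of the normalized vectors $f(H)w_i$ then tend to $\vp_\xi$ pointwise. By Lemma~\ref{limit}, $\xi$ is smooth and generates a representation weakly contained in $\pi$. This proves the first assertion.

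For $S\in\cA$ the map $t\mapsto e^{itH}S$ is norm continuous. Integrating against $L^1$-functions gives $\beta(f(H))=f(H^\sigma)$, and the equality of commutants follows. If $\beta$ is faithful, we may exchange $\pi$ and $\sigma$.
\end{proof}

\begin{cor}
Let $E\in\R$, and let $f,f'$ run through $C_c(]-\infty,E[)$. The hereditary subalgebra $\overline{\spn}\,f(H)\cA f'(H)$ is generated by the operators $f(H)$ and $f(H)\hat yf'(H)$, $y\in\g$.
\end{cor}
\begin{proof}
Let $\mathcal B$ be the $C^*$-algebra generated by these operators. Since $\hat y^2f'(H)$ is bounded, $f(H)\hat yf'(H)$ is the norm limit of $\frac1{it}f(H)(\pi(\exp ty)-1)f'(H)$. So $\mathcal B$ lies in the hereditary subalgebra.

Let $\beta$ be the universal representation of $\cA$ and $J=\,]-\infty,E[$. The weak closure of $\beta(\mathcal B)$ contains $P=1_J(H^\sigma)$ and $\sigma_J(\g)$. By Corollary~\ref{bicomm} it contains $P\beta(\cA)P$. The Hahn--Banach Theorem now gives the assertion.
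\end{proof}

\subsection{Vacuum representations}

\begin{dfn}
An element $x\in W_\pi$ is \textit{regular} if $F_\pi(x)$ is a single point $\lambda$. A highest weight representation for a regular element is a \textit{vacuum representation}. Its \textit{lowest classical frequency} $m(x,\lambda)\in[0,\infty]$ is the infimum of the positive points in the supports of the Fourier transforms of the functions $t\mapsto\lambda([y_t,y])$, $y\in\g$.
\end{dfn}

Every $\alpha\in F_\pi(x)$ dominates $e_\pi$ and agrees with it at $x$. So $x$ is regular if the concave function $e_\pi$ is G\^ateaux differentiable at $x$. If $\g$ is a separable Fr\'echet space, Mazur's Theorem shows that regular elements are dense in $W_\pi$. The element $x$ is also regular if $e_\pi(x)$ is an isolated simple eigenvalue. To see this, use a smaller interval than $[0,1]$ in the proof of Lemma~\ref{exist}.

\begin{thm}\label{vac}
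Let $\pi=\pi_{x,\lambda}$ be a vacuum representation.
\begin{itemize}
\item[\rm(a)] Every vacuum representation $\pi_{x',\lambda'}$ with $\lambda'\in\Ad^*(G)\lambda$ is equivalent to $\pi$.
\item[\rm(b)] The spectral gap $\inf(\Spec K\setminus\{0\})$ of $K=H_x-\lambda(x)$ equals $m(x,\lambda)$.
\item[\rm(c)] If $m(x,\lambda)>0$, then every representation weakly equivalent to $\pi$ contains $\pi$.
\item[\rm(d)] If $m(x,\lambda)=0$ and $G$ is separable, then uncountably many inequivalent irreducible semibounded representations are weakly equivalent to $\pi$.
\end{itemize}
\end{thm}
\begin{proof}
By Theorem~\ref{hw}(a), $\ker K=\C v$. Hence the measures $\nu_y$ in \eqref{sine} live on $]0,\infty[$.

(a) After conjugation we may assume $\lambda'=\lambda$. We mark the objects belonging to $\pi_{x',\lambda}$ with a prime. As $v'$ is an eigenvector for $x'$, we have $\lambda([\g,x'])=0$. Equation \eqref{sine} for $y=x'$ then gives $\xi_{x'}=0$. So $v$ lies in the kernel of the operator $L:=H_{x'}-\lambda(x')$ of the representation $\pi$.

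Let $\tilde\nu_y$ be the spectral measure of $L$ for $\xi_y$. The calculation in \eqref{sine} does not use positivity, so $\tilde\nu_y$ and $\nu'_y$ have the same odd part. Since $\nu'_y$ lives on $]0,\infty[$, this gives $\tilde\nu_y\geq\nu'_y$, and thus $\|\xi_y\|\geq\|\xi'_y\|$. By symmetry these norms are equal. Therefore $\tilde\nu_y=\nu'_y$.

Put $d(a):=\la av,v\ra-\la av',v'\ra$, and suppose that $d$ vanishes on $\cU_n$. Let $a\in\cU_n$ and $y(t):=\Ad(\exp tx')y$. Then $d(a\,\widehat{y(t)})=d(\widehat{y(t)}\,a)$. The left hand side equals
$$\la e^{itL}\xi_y,a^*v\ra-\la e^{itK'}\xi'_y,a^*v'\ra.$$
It is therefore of the form $\int e^{it\kappa}d\mu(\kappa)$ with a finite measure $\mu$ on $]0,\infty[$. In the same way, the right hand side comes from a measure on $]-\infty,0[$. So both sides vanish, and $d=0$ by induction. By Lemma~\ref{integ}, the isometry $av\mapsto av'$ extends to an equivalence.

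(b) By \eqref{sine}, $m(x,\lambda)$ is the infimum of the supports of the $\nu_y$. So the gap is at most $m(x,\lambda)$. Conversely, let $0<s<m(x,\lambda)$ and $J:=\,]-\infty,\lambda(x)+s[$. Then $\pi_J(y)v=\lambda(y)v$ for all $y$, so the projection onto $\C v$ lies in $\pi_J(\g)'$. As $\pi$ is irreducible, Theorem~\ref{low} gives $\cH_J=\C v$. Hence the gap is at least $s$.

(c) By (b), the projection $q$ onto $\C v$ equals $f(H)$ for some $f\in C_c^\infty(\R)$. It satisfies $q\pi(g)q=\vp_v(g)q$. Let $\rho$ be weakly equivalent to $\pi$. By \eqref{meas}, $f(H^\rho)$ is a non-zero projection which satisfies the same relations. Every unit vector in its range has the state $\vp_v$.

(d) We claim that $\cA$ contains no non-zero compact operator. Otherwise $q\in\cA$, by irreducibility. By (b) there are unit vectors $v_n\perp v$ in the spectral subspaces of $K$ for $]0,\frac1n]$. The limit provided by Lemma~\ref{limit} has its momentum in $F_\pi(x)=\{\lambda\}$, so its state is $\vp_v$ by Theorem~\ref{hw}(b). The algebra $\cA$ lies in the norm closure of the operators $\pi(\mu)$ with $\mu$ compactly supported. Hence $0=\la qv_n,v_n\ra\to\la qv,v\ra=1$ along a subnet, a contradiction.

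The rest is a standard category argument. The algebra $\cA$ is separable, because $g\mapsto\pi(g)f(H)$ is norm continuous. Its pure states form a Baire space in which the vector states of $\pi$ are dense (\cite[\S3.4]{Di77}). None of these vector states vanishes on a non-zero ideal. By separability, there are countably many non-zero closed ideals such that every non-zero closed ideal contains one of them. So the pure states with faithful GNS representation form a dense $G_\delta$-set.

Let $\beta$ be a faithful irreducible representation of $\cA$. Its range contains no non-zero compact operator. Otherwise $\beta$ and $\pi$ would both be irreducible on an ideal isomorphic to the compact operators, and hence equivalent. The vector states of $\beta$ are covered by countably many weak-$*$-closed sets $\{\omega:\|\omega-\omega_k\|\leq1\}$, where the $\omega_k$ are vector states of $\beta$. By Glimm's Lemma (\cite[Lem.~II.5.1]{Da96}), every state is a weak-$*$-limit of vector states of $\beta$ whose vectors tend weakly to $0$. Their distance from $\omega_k$ tends to $2$. So the above sets are nowhere dense among the pure states.

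Thus $\cA$ has uncountably many inequivalent faithful irreducible representations, and Lemma~\ref{host} completes the proof.
\end{proof}

\subsection{Oscillator groups}

Consider the Fock representation of a standard oscillator group $G_A$. By the formula for the support function in \cite[Sect.~2.3]{Ze15}, we have $e_\pi(t,w,s)=t-\|w\|^2/(2s)$ for $s>0$. Hence $x=(0,0,1)$ is regular. For $y=(0,w,0)$ we have $\lambda([y_t,y])=\operatorname{Im}\la Ae^{itA}w,w\ra$, so that $m(x,\lambda)=\inf\Spec A$. Thus for separable $G_A$ the alternative in Theorem~\ref{vac} is decided by whether $\inf\Spec A>0$.

An enlarged oscillator group shows that Theorem~\ref{hw}(d) does not extend to all irreducible representations.

\begin{prop}\label{counter}
There is a connected Banach--Lie group with two irreducible semibounded representations which have the same momentum set but are not weakly equivalent.
\end{prop}
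\begin{proof}
Let $(u_k)$ be the standard basis of $\ell^2$, and define $Du_k:=u_k/k$. The operators $DbD$, $b\in B(\ell^2)$, form a Banach $*$-algebra under the norm $\|b\|$. Let $L$ be the identity component of the group of unitary operators of the form $1+DbD$. It acts smoothly on the Hilbert space $V:=D\ell^2$, where $Dw$ has the norm $\|w\|$. Put $G:=\Heis(V)\rtimes L$, using the symplectic form of $\ell^2$.

Let $\pi$ be the representation of $G$ on the symmetric Fock space over $\ell^2$. The vacuum $\Omega$ is a smooth cyclic vector. The element $y=(t,Dw,iDbD)$ acts by
$$H_y=t+\tfrac1{\sqrt2}\big(a(Dw)+a^*(Dw)\big)+\mathrm d\Gamma(DbD).$$
We have $a^*(Dw)a(Dw)\leq\|w\|^2\,\mathrm d\Gamma(D^2)$. For $b\geq\frac12$ this gives $e_\pi(y)\geq t-\|w\|^2$, so $\pi$ is semibounded.

Let $\tau$ be the bounded representation $G\to L\subset\mathrm U(\ell^2)$, and put $\rho:=\pi\otimes\tau$. It is irreducible, because $\Heis(V)$ acts irreducibly on Fock space and $L$ acts irreducibly on $\ell^2$. We have $e_\rho=e_\pi+e_\tau$. If $e_\pi(y)>-\infty$, then testing on the vectors $u^{\otimes n}$ shows $DbD\geq0$. As $DbD$ is compact, this gives $e_\tau(y)=0$. Therefore $e_\rho=e_\pi$ and $I_\rho=I_\pi$.

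Now choose $y=(0,0,iDbD)$ such that $DbD$ is the projection onto $\C u_1$. Let $q$ be the projection onto $\ker(H_y-1)$. It is given by an integral over the periodic group $\exp\R y$. In $\pi$, the operator $q\pi(g)q$ is a multiple of $q$ for each $g\in\Heis(\C u_1)$. In $\rho$, the range of $q$ contains $\Omega\otimes u_1$ and $a^*(u_1)\Omega\otimes u_2$, whose states differ on $\Heis(\C u_1)$. By \eqref{meas}, $\rho$ is not weakly contained in $\pi$.
\end{proof}

\appendix
\section{Appendix: Lowering operators for bounded Hamiltonians}

Let $X$ and $Y$ be bounded self-adjoint operators. For $h\in C_c^\infty(\R)$ with $h(\kappa)=\int\check h(t)e^{it\kappa}dt$ we put
$$h(\ad X)Y:=\int\check h(t)\,e^{itX}Ye^{-itX}\,dt.$$
This operator has norm at most $\|\check h\|_1\|Y\|$. If $h$ is supported in $]-\infty,s]$, it maps the spectral subspace $X\leq a$ into the spectral subspace $X\leq a+s$ (\cite{Ar74}). It depends only on the values of $h$ near $[-2\|X\|,2\|X\|]$, and so it is defined for every smooth $h$.

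We fix a smooth decreasing function $\vartheta:\R\to[0,1]$ with $\vartheta(\kappa)+\vartheta(-\kappa)=1$ and $\vartheta=0$ on $[1,\infty[$.

\begin{lem}\label{lowering}
For $\delta>0$ the operator $Z:=\vartheta(\delta^{-1}\ad X)Y$ satisfies $Z+Z^*=Y$. If $-X\leq Y\leq X$, then
$$\|Zw\|\leq C\big(\delta\|w\|+\delta^{-1/2}\|Y\|\,\|X^{1/2}w\|\big)$$
for all vectors $w$, where $C$ depends only on $\vartheta$.
\end{lem}
\begin{proof}
The first assertion follows from $Z^*=\vartheta(-\delta^{-1}\ad X)Y$.

Choose a smooth function $\chi$ with support in $[-4,4]$ and $\chi=1$ on $[-2,2]$. Put $h(\kappa):=\chi(\kappa/2)-\chi(\kappa)$ for $\kappa<0$, and $h(\kappa):=0$ otherwise. Then $h$ is smooth, it is supported in $[-8,-2]$, and
$$\vartheta(\kappa)=\vartheta(\kappa)\chi(\kappa)+\sum_{n\geq0}h(2^{-n}\kappa).$$
Accordingly $Z=Z'+\sum_nZ_n$, where the sum is finite. Since $\|\check h\|_1$ does not change under dilation of $h$, each term has norm at most $C_1\|Y\|$ with a fixed constant $C_1$.

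The hypothesis implies $X\geq0$. For $Q_s:=1_{[0,s]}(X)$ we have $\|(1-Q_s)w\|\leq s^{-1/2}\|X^{1/2}w\|$. The operator $Z_n$ lowers $X$ by at least $2^{n+1}\delta$. Hence $Z_nQ_{2^n\delta}=0$, and
$$\|Z_nw\|\leq C_1\|Y\|\,(2^n\delta)^{-1/2}\|X^{1/2}w\|.$$
The operator $Z'$ raises $X$ by at most $\delta$, so that $Z'Q_\delta=Q_{2\delta}Z'Q_\delta$. From $-X\leq Y\leq X$ we get $\|Q_{2\delta}YQ_{2\delta}\|\leq2\delta$, and thus $\|Q_{2\delta}Z'Q_{2\delta}\|\leq2C_1\delta$. Therefore
$$\|Z'w\|\leq2C_1\delta\|w\|+C_1\|Y\|\,\delta^{-1/2}\|X^{1/2}w\|.$$
Adding these estimates proves the lemma.
\end{proof}

\end{document}
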